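# Minimizing Approximately Convex Functions with Nearly Optimal Noise Tolerance and Nearly Optimal Query Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** A function on a convex body in $\mathbb R^n$ is approximately convex if it lies within $\beta$ of an unknown convex function. Such a function can have arbitrarily many local minimizers. Two obstructions to minimizing it are known. Polynomially many evaluations cannot guarantee an error much below $n\beta$, and about $n^2$ evaluations are needed even when $\beta=0$. We show that both limits can be met at once. A randomized method reaches error $\tilde O(n\beta)$ with $\tilde O(n^2)$ evaluations, without any assumption of smoothness or conditioning. The classical bound at this noise level, obtained by simulated annealing, is $\tilde O(n^{4.5})$. Our method alternates a cutting-plane step with an inspection. The cutting-plane step uses a new potential that tolerates cuts with a quadratic error. The inspection moves and narrows a Gaussian sampling distribution until $\tilde O(n)$ evaluations suffice to produce such a cut. The result concerns the number of evaluations; the arithmetic cost is not claimed to be polynomial.

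## 1 Introduction

This paper determines, up to logarithmic factors, the cost of globally minimizing a convex function that has been perturbed as much as the problem allows.

Consider the problem
$$
\operatorname*{minimize}_{x\in K}\ F(x)=f(x)+r(x),\qquad f\ \text{convex},\quad |r(x)|\le\beta, \tag{1}
$$
where $K\subset\mathbb R^n$ is a known convex body. Only values of $F$ are available. The decomposition is unknown, and $r$ may be discontinuous.

Chen, Sun and Yin [6] proposed to solve such problems by alternating a descent method with an inspection of sample points near the current iterate. Suppose $f$ is $L$-smooth and $\mu$-strongly convex. Inspecting blocks of $d'$ variables then costs $e^{O(d')}$ evaluations per block and gives error $O\big(\frac n{d'}\frac L\mu\beta\big)$. This leaves two questions. What error is achievable at polynomial cost for a general convex $f$? How small can that cost be?

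A factor of nearly $n$ in the error is unavoidable. This is due to Risteski and Li [21], and the following example gives a short proof.

**Proposition 1.** *Let $\log(8k+8)\le n/8$. There is a ball $K$ such that every randomized algorithm making $k$ evaluations has, on some instance of (1) with $\beta=1/2$, error at least*
$$\frac{n\beta}{4\log(8k+8)}$$
*with probability at least $3/4$.*

*Proof.* Let $\lambda^2=2\log(8k+8)/n\le1/4$, and let $K$ be the centered ball of radius $\lambda^{-2}$. For a unit vector $v$, put $T_v=\{x:|\langle v,x\rangle|\le\lambda\|x\|\}$ and
$$f_v(x)=\sup_{z\in T_v}\big\{\langle z,x\rangle-\tfrac12\|z\|^2-\langle v,x-z\rangle\big\}.$$
This function is convex. The expression in braces is at most $\frac12\|x\|^2-\frac12\|x-z\|^2+\|x-z\|$, so $f_v\le\frac12\|x\|^2+\frac12$. Taking $z=x$ gives $f_v\ge\frac12\|x\|^2$ on $T_v$. Define $F_v=\frac12\|x\|^2$ on $T_v$ and $F_v=f_v$ elsewhere. Then $|F_v-f_v|\le\frac12$.

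At $x=(\lambda^{-2}-1)v$ we have $F_v(x)=f_v(x)\le1-\lambda^{-2}/2\le-\lambda^{-2}/4$.

Run the algorithm on $\frac12\|x\|^2$ and draw $v$ uniformly. A fixed point lies outside $T_v$ with probability at most $2e^{-n\lambda^2/2}$. So, with probability at least $3/4$, all $k$ queries and the output lie in $T_v$. The algorithm then behaves identically on $F_v$, and its output has $F_v\ge0$. ∎

There is a separate obstruction on the cost. For convex $O(1)$-Lipschitz functions on the unit ball and accuracy $n^{-1/2}$, every randomized algorithm with success probability $1/2$ needs $\Omega(n^2/\log n)$ evaluations, even if they are exact [24].

We prove that there is no further obstruction: **error $\tilde O(n\beta)$ is attainable with $\tilde O(n^2)$ evaluations.** Up to logarithms, the largest tolerable nonconvexity adds nothing to the worst-case query complexity of convex minimization.

A cutting-plane method needs about $n$ cuts, so each cut must cost about $n$ evaluations. Finite differences with short steps are cheap, but $r$ can distort their slopes too much. Averaging over a wide neighborhood suppresses the effect of $r$, but the kinks and curvature of $f$ then cause a large variance.

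We keep the neighborhood wide and remove the variance. Whenever a sample reveals a large gradient, we move the sampling distribution along a sparse part of that gradient and narrow it in those coordinates. Each move raises a median value of the function, so there cannot be many moves. The resulting cut is less accurate in the narrowed directions. We therefore also need a cutting-plane method that only requires cuts to be accurate on average.

### 1.1 Related work

#### 1.1.1 Approximately convex minimization

Belloni, Liang, Narayanan and Rakhlin [2] reach error $\varepsilon$ for $\beta=\varepsilon/n$ with $\tilde O(n^{4.5})$ evaluations, using simulated annealing. Their method runs in polynomial time. Li and Zhang [14] give a quantum algorithm with $\tilde O(n^3)$ queries.

Risteski and Li [21] identify the noise threshold for polynomial-time minimization of Lipschitz functions, up to logarithms. It is $\varepsilon/n$ at high accuracy. Thresholds for smoother classes appear in [18]. We know of no earlier method with a nearly quadratic number of evaluations near the threshold $\varepsilon/n$.

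#### 1.1.2 Convex minimization from function values

Protasov [20] uses $\tilde O(n^2)$ exact evaluations. Lee, Sidford and Vempala [13] obtain $\tilde O(n^2)$ in polynomial time, but their analysis requires polynomially smaller evaluation errors than ours. Nearly quadratic lower bounds are due to Kerger [10] for deterministic methods and to Zhang, Zhang, Qi and Lin [24] for randomized methods.

#### 1.1.3 Ideas used in the proof

Our potential combines a polar-volume integral, as in the universal barrier [16] and the functional Santaló point [1], with the log-determinant of optimal design [11]. The probability measure it produces is a moment measure in the sense of [7].

We also use the $\varepsilon$-directional derivative [3], Gaussian gradient estimates [17], sparsification of subspaces of $L_1$ [22], and the one-bit correlation estimator of Plan and Vershynin [19]. The principle that low-complexity gradients allow useful shifts of a Gaussian is related to [8]. The new ingredients are Theorems 4 and 7.

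### 1.2 Notation

We write $\|\cdot\|$ for the Euclidean norm. The operations $a\circ b$, $a/b$ and $|a|$ on vectors are coordinatewise. The letters $C,c$ denote positive absolute constants, and $\tilde O$ hides polylogarithmic factors. The vectors $\xi,\xi',\zeta$ are standard Gaussian. We use the following standard facts.

- **(G1)** If $\phi$ is $L$-Lipschitz, then $\Pr(|\phi(\xi)-\mathbb E\phi(\xi)|>t)\le2e^{-t^2/(2L^2)}$ and $\operatorname{Var}\phi(\xi)\le\mathbb E\|\nabla\phi(\xi)\|^2$ [5].
- **(G2)** If $\Pr(\xi\in E)\ge1/4$, then $\Pr(\operatorname{dist}(\xi,E)>t)\le4e^{-t^2/4}$ [15].
- **(B)** If a symmetric convex set $E$ has probability $p>1/2$ under a log-concave law, then the complement of $tE$ has probability at most $p\big(\frac{1-p}p\big)^{(t+1)/2}$ for $t\ge1$ [4].
- **(F)** Consider a martingale with differences bounded by $b$. The probability that its predictable quadratic variation is at most $V$, while some partial sum exceeds $C(\sqrt{Vt}+bt)$ in absolute value, is at most $2e^{-t}$ [9].

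### 1.3 Organization

Section 2 states the main theorem, develops its components, and assembles the method. Section 3 concludes.

## 2 Main Results

Section 2.1 states the result. Section 2.2 constructs the cutting-plane step, Sections 2.3 and 2.4 construct the inspection, and Section 2.5 combines them.

### 2.1 Global optimality bounds

**Assumption 1.** *In (1), $n\ge2$ and $\sup_Kf-\inf_Kf\le B$ for a known $B$.*

Fix an accuracy $\varepsilon\in(0,B]$ and a failure probability $\gamma\in(0,1/2)$. Set
$$\Lambda=\log\frac{nB}{\varepsilon\gamma},\qquad \ell=\Big\lceil C_0\log\frac{n\Lambda}{\gamma}\Big\rceil,$$
where $C_0$ is a sufficiently large absolute constant.

**Theorem 2.** *Under Assumption 1, suppose that*
$$\beta\le\frac{c\,\varepsilon}{n\,\ell^{8}}.$$
*There is a randomized algorithm that evaluates $F$ at no more than $Cn^2\Lambda^2\ell^{12}$ points of $K$ and, with probability at least $1-\gamma$, returns $\bar x\in K$ with*
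$$F(\bar x)-\inf_KF\le\varepsilon.$$

The instances in Proposition 1 and in [24] have $B/\varepsilon$ polynomial in $n$. Hence both the noise level and the number of evaluations in Theorem 2 are optimal up to polylogarithmic factors.

**Remark 1.** The perturbations in [6] satisfy $|r(x)-r(y)|\le\alpha\|x-y\|+2\beta$. For $\alpha=0$ and convex $f$, this is (1) after adding a constant to $f$. Theorem 2 then replaces the condition number $L/\mu$ in the polynomial-cost bound of [6] by a polylogarithmic factor. For $\alpha>0$, it applies with $\beta+\frac\alpha2\operatorname{diam}K$ in place of $\beta$.

In the proofs, $C_0$ is chosen after all other constants. In particular, $e^\ell$ exceeds every fixed polynomial in $n,\Lambda,\ell$ that arises. We call an event *likely* if, conditionally on the past, it fails with probability at most $Ce^{-\ell}$. The proof uses only polynomially many likely events.

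### 2.2 Centers and inexact cuts

The method maintains a compact set $\mathcal X$ of candidates, which need not be convex. Call $\mathcal X$ *full* if its affine hull is $\mathbb R^n$. Write $\tilde x=(1,x)\in\mathbb R^{n+1}$. For a positive definite matrix $Q$ of order $n+1$, define
$$G_Q(a)=\max_{x\in\mathcal X}\{\langle a,x\rangle+\tilde x^TQ\tilde x\},\qquad \Phi(z,Q)=\log\int_{\mathbb R^n}e^{\langle a,z\rangle-G_Q(a)}\,da+\log\det Q .$$
The potential of a full set is
$$\boxed{\Psi(\mathcal X)=\sup_{Q\succ0}\ \inf_z\ \Phi(z,Q).}$$

**Lemma 3.** *Let $\mathcal X$ be compact and full.*

1. *The potential is attained at a pair $(z,Q)$ with $z\in\operatorname{int}\operatorname{conv}\mathcal X$. Put $G(a)=G_Q(a)-\langle a,z\rangle$, and let $\mu$ have density proportional to $e^{-G}$. Let $\nu$ be the law of the maximizer $x(a)$ in the definition of $G_Q(a)$, for $a\sim\mu$. Then*
$$\mathbb E_\mu a=0,\qquad \mathbb E_\nu x=z,\qquad \mathbb E_\nu\tilde x\tilde x^T=Q^{-1}.$$
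2. *The covariance $\Sigma$ of $\nu$ is invertible, and $(x-z)^T\Sigma^{-1}(x-z)\le2n$ for all $x\in\mathcal X$.*
3. *If $\mathcal X$ lies in the centered ball of radius $n$, then $\Psi(\mathcal X)\ge-Cn\log n$. If $\mathcal X$ contains the $2n$ points $x^\circ\pm\theta e_j$ with $0<\theta\le1$, then $\Psi(\mathcal X)\le Cn\log(n/\theta)$.*

*Proof.* The function $G_Q$ differs from the support function of $\mathcal X$ by a bounded function. So $\Phi(\cdot,Q)$ is finite exactly on $\operatorname{int}\operatorname{conv}\mathcal X$. It is strictly convex there and tends to $+\infty$ at the boundary, so it has a unique minimizer. Also $\Phi$ is Lipschitz in $Q$ on compact sets of positive definite matrices, uniformly in $z$. Hence $\min_z\Phi$ is continuous in $Q$, and the minimizers stay in a compact subset of the interior as $Q$ varies locally.

Choose a finite full subset of $\mathcal X$. Let $x^\circ$ be its barycenter, let $S_0\succ0$ be the average of its matrices $\tilde x\tilde x^T$, and let its convex hull contain $x^\circ+[-\rho,\rho]^n$. Then $G_Q(a)-\langle a,x^\circ\rangle$ is at least $\rho\|a\|_1$ and also at least $\operatorname{tr}(QS_0)$. Averaging these bounds gives
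$$\Phi(x^\circ,Q)\le n\log(4/\rho)-\tfrac12\operatorname{tr}(QS_0)+\log\det Q. \tag{2}$$
Thus the supremum over $Q$ is attained.

For each $Q$, the maximizer $x(a)=\nabla G_Q(a)$ is unique for almost every $a$. By dominated convergence, $\Phi$ is continuously differentiable, with
$$\partial_z\Phi=\mathbb E_\mu a,\qquad \partial_Q\Phi=Q^{-1}-\mathbb E_\nu\tilde x\tilde x^T.$$
Both derivatives vanish at the optimal pair, the second by Danskin's theorem. Integration by parts gives $\mathbb E_\mu\nabla G=0$ and $\mathbb E_\mu\langle a,\nabla G\rangle=n$. Since $\nabla G(a)=x(a)-z$, part 1 follows.

By Jensen's inequality,
$$\max_{x\in\mathcal X}\tilde x^TQ\tilde x=G(0)\le\mathbb E_\mu G=\mathbb E_\mu\langle a,\nabla G\rangle+\mathbb E_\nu\tilde x^TQ\tilde x=2n+1 .$$
Part 1 implies that $\Sigma$ is invertible and $\tilde x^TQ\tilde x=1+(x-z)^T\Sigma^{-1}(x-z)$. This proves part 2.

For the lower bound in part 3, take $Q=I/n^2$. Then $G_Q(a)\le n\|a\|_1+2$, and $\int e^{\langle a,z\rangle-n\|a\|_1}da\ge(2/n)^n$ for every $z$. For the upper bound, apply (2) to the given $2n$ points, for which $\rho=\theta/n$ and $\det S_0=(\theta^2/n)^n$. Then maximize over $Q$. ∎

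We call $z$ the *center* of $\mathcal X$ and $\nu$ its *design*. The next theorem shows that a cut makes constant progress whenever its error is small on average over the design.

**Theorem 4.** *There are absolute constants $\delta_0,c_0>0$ with the following property. Let $e\neq0$ be a vector and let $s(x)=\|H(x-z)\|$ for some matrix $H$. Suppose that*
$$\big(\mathbb E_\nu s^2\big)^{1/2}\le\delta_0\,\mathbb E_\nu|\langle e,x-z\rangle| .$$
*If $\mathcal X'=\{x\in\mathcal X:\langle e,x-z\rangle\le s(x)\}$ is full, then $\Psi(\mathcal X')\ge\Psi(\mathcal X)+c_0$.*

*Proof.* Rescale $e$ and $H$ so that $\mathbb E_\nu|\langle e,x-z\rangle|=1$. Put
$$q(x)=\tfrac12\big(\delta_0+s(x)^2/\delta_0\big)\ge s(x),$$
and write $q(x)=\tilde x^TM\tilde x$ with $M\succeq0$. Then $\operatorname{tr}(Q^{-1}M)=\mathbb E_\nu q\le\delta_0$. Therefore $Q'=Q-M$ is positive definite, and $\det Q'\ge(1-\delta_0)\det Q$.

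For $x\in\mathcal X'$ and $t\in[0,1]$ we have $t\langle e,x-z\rangle\le q(x)$. Hence
$$\langle a,x-z\rangle+\tilde x^TQ'\tilde x\le\langle a-te,x-z\rangle+\tilde x^TQ\tilde x\le G(a-te).$$
The function $\bar G(a)=\min_{0\le t\le1}G(a-te)$ is convex and at most $G$. Using $Q'$ in the definition of $\Psi(\mathcal X')$ gives
$$\Psi(\mathcal X')-\Psi(\mathcal X)\ge\log(1-\delta_0)+\inf_w\log\frac{\int e^{\langle a,w\rangle-\bar G(a)}\,da}{\int e^{-G(a)}\,da}. \tag{3}$$

Let $\bar\mu$ be the measure with density $e^{-\bar G}/\int e^{-G}$, so that $\bar\mu\ge\mu$. On a line $a_0+te$, the function $e^{-G}$ is unimodal in $t$. Replacing $G$ by $\bar G$ increases its integral in $t$ by its maximum, which is half its total variation. Consequently,
$$\bar\mu(\mathbb R^n)=1+\tfrac12\mathbb E_\mu|\langle\nabla G,e\rangle|=\tfrac32 .$$

Fix $w$, and put $Y=\langle a,w\rangle$ and $\omega=\mathbb E_\mu|Y|$. Since $\mathbb E_\mu Y=0$,
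$$\mathbb E_\mu e^Y\ge1+\tfrac12\mathbb E_\mu Y_+^2\ge1+\omega^2/8 .$$
By Markov's inequality, the slab $\{|Y|\le16\omega\}$ has probability at least $\frac23\cdot\frac{15}{16}=\frac58$ under the log-concave law $\frac23\bar\mu$. Fact (B) with $t=7$ gives $\bar\mu(|Y|>112\omega)<1/4$. So the measure $\bar\mu-\mu$, whose total mass is $1/2$, puts mass at least $1/4$ on $\{|Y|\le112\omega\}$. It follows that
$$\int e^Y\,d\bar\mu\ge1+\omega^2/8+e^{-112\omega}/4\ge1+c .$$
Substitute this into (3) and take $\delta_0$ small. ∎

### 2.3 Reduction to a sublinear function

Fix $z\in\operatorname{int}K$. The $\varepsilon$-directional derivative of $f$ at $z$ is
$$p(w)=\inf\big\{t\,[f(z+w/t)-f(z)+\varepsilon]:\ t>0,\ z+w/t\in K\big\}.$$
The expression being minimized is convex and positively homogeneous in $(w,t)$, so $p$ is sublinear. Its finiteness is checked in the next proof. Taking $t=1$ gives
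$$p(x-z)\le f(x)-f(z)+\varepsilon\qquad(x\in K). \tag{4}$$

**Lemma 5.** *Let $0<\eta\le1$ and $\beta\le\eta\varepsilon/40$. For every $w$, using $O(\log\frac{2B}{\varepsilon\eta})$ evaluations of $F$, one can compute $\hat p(w)$ with*
$$|\hat p(w)-p(w)|\le\eta\max\{p(w),p(-w)\}.$$
*Moreover, $p(w)+p(-w)>0$ for $w\ne0$.*

*Proof.* Assume $w\neq0$. Let $t_w$ be the smallest admissible $t$, and put $\bar t=t_w+t_{-w}$. For $a\in\partial f(z)$, the expression defining $p(w)$ is at least $\langle a,w\rangle+\varepsilon t$. Also $p(w)\le2Bt_w$. Hence the convex function
$$\chi(t)=t[f(z+w/t)-f(z)+\varepsilon]+p(-w)$$
satisfies $\chi(t)\ge\varepsilon t$, and its infimum $\chi_*=p(w)+p(-w)$ lies in $[\varepsilon\bar t,2B\bar t]$. We may therefore restrict $t$ to $I=[t_w,2B\bar t/\varepsilon]$. On this interval $\chi\le8(B/\varepsilon)^2\chi_*$.

Let $\lambda=\eta/20$. Replacing $f$ by $F$ changes $\chi(t)$ by at most $2\beta t\le\lambda\chi(t)$. Thus we can evaluate $\chi$ to relative accuracy $\lambda$, apart from the unknown additive constant $p(-w)$, which does not affect comparisons.

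Perform ternary search. Evaluate at the two trisection points of the current interval, and discard the outer third adjacent to the larger measured value. Let $t'$ be that trisection point and $t''$ the other one. Then $\chi(t'')\le(1+3\lambda)\chi(t')$. By convexity, $\chi\ge(1-3\lambda)\chi(t')$ on the discarded third.

Stop when the remaining interval is shorter than $\theta|I|$, where $\theta=\lambda(\varepsilon/B)^2/8$. For every $t_0\in I$, some point of $t_0+\theta(I-t_0)$ has been discarded, and at that point $\chi\le\chi(t_0)+\lambda\chi_*$. Let $\hat p(w)$ be the smallest measured value of $t[F(z+w/t)-F(z)+\varepsilon]$. Then
$$(1-\lambda)\chi_*\le\hat p(w)+p(-w)\le\frac{(1+\lambda)^2}{1-3\lambda}\chi_*\le(1+10\lambda)\chi_* .$$
Since $\chi_*\le2\max\{p(w),p(-w)\}$, the claim follows. ∎

We will inspect $p$ along a finite family of directions drawn from the design.

**Lemma 6.** *Let $\nu$ satisfy $\mathbb E_\nu xx^T=I$ and be supported on $\{\|x\|^2\le2n\}$. For $m=\lceil Cn\log n\rceil\ge2n$, there are $x_1,\dots,x_m$ in its support such that*
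$$S:=\sum_ix_ix_i^T\succeq\frac m2I,\qquad \frac1m\sum_i|\langle a,x_i\rangle|\le30\,\mathbb E_\nu|\langle a,x\rangle|\quad\text{for all }a. \tag{5}$$

*Proof.* Draw the $x_i$ independently from $\nu$. By the matrix Chernoff inequality [23], the first property fails with probability at most $ne^{-m/(16n)}<1/3$.

Let $\mathcal A=\{a:\mathbb E_\nu|\langle a,x\rangle|\le1\}$. For $a\in\mathcal A$ we have $\|a\|^2=\mathbb E_\nu\langle a,x\rangle^2\le\sqrt{2n}\|a\|$, so $\|a\|\le\sqrt{2n}$. Let $v=\sum_i\pm x_i$ with independent uniform signs. For fixed $x$ in the support, $|\langle x,v\rangle|\le2nm$, and Bernstein's inequality gives
$$\Pr(|\langle x,v\rangle|>m)\le2e^{-3m/(16n)}\le(2n)^{-3}.$$
For $a\in\mathcal A$, split the identity $\langle a,v\rangle=\mathbb E_\nu\langle a,x\rangle\langle x,v\rangle$ according to whether $|\langle x,v\rangle|\le m$. Cauchy–Schwarz gives
$$\langle a,v\rangle\le m+(2n)^{3/2}m\,\nu\{x:|\langle x,v\rangle|>m\}^{1/2}.$$
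Hence $\mathbb E\sup_{\mathcal A}\langle a,v\rangle\le2m$. Symmetrization and contraction [12, Lemma 6.3 and Theorem 4.12] yield
$$\mathbb E\sup_{a\in\mathcal A}\frac1m\sum_i|\langle a,x_i\rangle|\le1+\frac4m\cdot2m=9 .$$
By Markov's inequality, the second property fails with probability at most $3/10$. ∎

### 2.4 Inspection of a sublinear function

Let $P:\mathbb R^m\to\mathbb R$ be sublinear and not identically zero. Put $N(w)=\max\{P(w),P(-w)\}$. This is a seminorm, and $|P(w)-P(w')|\le N(w-w')$. Suppose that an oracle returns $\hat P(w)$ with
$$|\hat P(w)-P(w)|\le\eta N(w).$$
Recall that every subgradient of $P$ belongs to the convex set $\partial P(0)=\{g:\langle g,w\rangle\le P(w)\text{ for all }w\}$.

**Theorem 7.** *There is an absolute constant $C_1$ such that the following holds for every constant $\kappa>0$ and $\eta=c_\kappa/(m\ell^7)$. Algorithm 1 makes $O_\kappa(m\ell^{11})$ oracle calls and returns $Z>0$ and $u,\tau,\hat g\in\mathbb R^m$, with $\|u\|_\infty=1$.*

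*Fix a set $\mathcal Y\subset\mathbb R^m$ of at most $m$ vectors and a linear map $\Pi$ on $\mathbb R^m$. Except with probability $(m\ell)^Ce^{-\ell}$, there is $g\in\partial P(0)$ such that*

1. $\langle g,u\rangle\ge Z/4$;
2. $\|\tau\|\le C_1\sqrt m\,\ell^{3/2}$;
3. *for all $y\in\mathcal Y\cup\{\Pi u\}$,*
$$|\langle\hat g-g,y\rangle|\le\frac{\kappa Z\,\|\tau\circ y\|}{m\ell^{3/2}}.$$

The algorithm does not need to know $\mathcal Y$ or $\Pi$.

#### 2.4.1 The algorithm

The algorithm proceeds in *passes*. Each pass has a reference direction $u$ and a scale $Z$. Within a pass we divide all values by $Z$, so that $Z=1$, and we rescale $\hat g$ at the end. The parameters are
$$A=C\ell,\quad \sigma=c/\ell,\quad R=C\ell,\quad \vartheta=C\eta\ell,\quad T=\lceil C_\kappa m\ell^6\rceil .$$
Only the constants in $T$ and $\eta$ depend on $\kappa$.

The *state* is a displacement $d\in\mathbb R^m$ and a vector $\tau$ of positive integers. It defines the sample point and its scaled gradient
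$$X(\xi)=Ru+d+\sigma\,\xi/\tau,\qquad b(\xi)=\nabla P(X(\xi))/\tau .$$
The gradient exists almost surely.

We look for large values of $\|b\|$ at the *levels* $\rho=2^j/\sqrt m$, $j=0,\dots,\ell$. At a point $X=X(\xi)$ and a level $\rho$, put $h=A\vartheta/\rho$, which is at most $\sigma$, and define
$$D(\zeta)=\frac{P(X+h\zeta/\tau)-P(X)}h,\qquad \delta(\zeta)=D(\zeta)+D(-\zeta).$$
Convexity gives
$$0\le D(\zeta)-\langle b,\zeta\rangle\le\delta(\zeta). \tag{6}$$
Let $\hat D$ and $\hat\delta$ denote the measured versions. Let $\mathcal D_k$ be the set of vectors in $\{0,\pm1\}^m$ with exactly $k$ nonzero entries. We use two subroutines.

**Test$(X,\rho)$.** Draw $J=\lceil A\ell\rceil$ Gaussian directions. Raise an *alarm* if $\hat\delta\le5\rho/A$ for all of them and the root mean square of their values $\hat D$ is at least $\rho/2$.

**Search$(X,\rho)$.** Draw fresh Gaussian directions $\zeta_1,\zeta_2,\dots$ as needed. For $k=1,\dots,m$, let $\hat b_k$ be the average of $\operatorname{sign}(\hat D(\zeta_j))\zeta_j$ over the first $\lceil Ck\ell^2\rceil$ directions. At the first $k$ for which some $\Delta\in\mathcal D_k$ has $\langle\hat b_k,\Delta\rangle\ge\frac12\sqrt{k/\ell}$, return that $\Delta$.

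> **Algorithm 1 (inspection).**
>
> 1. Draw $C\ell$ Gaussian vectors $\xi$. Among the points $\pm\xi/\|\xi\|_\infty$, let $u$ have the largest measured value, and let $Z$ be that value.
> 2. Start a pass with $d=0$ and $\tau=(1,\dots,1)$. For $t=1,\dots,T$:
>    - (a) Draw $\xi,\xi'$ and record $\hat g_t=\sigma^{-1}\big(\hat P(X(\xi))-\hat P(X(\xi'))\big)\,\tau\circ\xi$.
>    - (b) Draw $C\ell$ fresh points $X(\xi)$, and test each at every level. If there is no alarm, go to the next round.
>    - (c) Choose an alarm $(X,\rho)$ with the largest $\rho$, and let $\Delta=\mathrm{Search}(X,\rho)$. *Move*: set $d\leftarrow d+\Delta/\tau$, and then $\tau\leftarrow\tau+|\Delta|$.
>    - (d) If $d\ne0$, evaluate $\hat P$ at $\pm d/\|d\|_\infty$. If the larger value exceeds $2Z$, make that point and that value the new $u$ and $Z$, and restart step 2.
> 3. Return $Z$, $u$, $\tau$ and $\hat g=T^{-1}\sum_t\hat g_t$.

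The algorithm aborts if a search fails or the budget of Theorem 7 is exhausted. We show that neither happens on the likely events below.

#### 2.4.2 Basic bounds

Let $L_N$ be the Lipschitz constant of $N$; it is also a Lipschitz constant for $P$. Some linear functional of norm $L_N$ is dominated by $N$, so $L_N\le\sqrt{\pi/2}\,\mathbb EN(\xi)$. By (G1) and the Paley–Zygmund inequality, $N(\xi)\ge\frac12\mathbb EN(\xi)$ with probability at least $c$. Also, $\|\xi\|_\infty\le C\sqrt\ell$ is likely. So it is likely that the initial $Z$ is at least $c\,\mathbb EN(\xi)/\sqrt\ell$.

Each restart doubles $Z$, and always $Z\le2\sqrt m\,L_N$. Thus there are $O(\ell)$ passes. In each pass, after normalization,
$$\mathbb EN(\xi)\le C\sqrt\ell,\qquad L_N\le C\sqrt\ell,\qquad \tfrac12\le P(u)\le N(u)\le2. \tag{7}$$

Successive moves change a coordinate of $d$ by $1,\frac12,\frac13,\dots$ in absolute value. Hence $\|d\|_\infty\le1+\log T\le\ell$. By step (d), every state that survives the restart check satisfies
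$$N(d)\le3\ell. \tag{8}$$

Jensen's inequality gives $\mathbb EN(\xi/\tau)\le\mathbb EN(\xi)$. By (G1) and (7), the bounds $N(\sigma\xi/\tau)\le C$ and $N(h\zeta/\tau)\le C$ are likely. Thus all points queried in steps (a)–(c) have $N\le C\ell$, and their evaluation errors are at most $\vartheta$. In particular,
$$|\hat D-D|\le2\rho/A,\qquad|\hat\delta-\delta|\le4\rho/A. \tag{9}$$

#### 2.4.3 Detecting and using a large gradient

Call a point drawn in step (b) *clean* if $\|b\|\in[\rho,2\rho)$ for some level $\rho$, and $\delta\le\rho/A$ for all $J$ directions in its test at that level. This definition involves only exact values of $P$. By (7), every $\|b\|\ge m^{-1/2}$ belongs to some level.

**Lemma 8.**

1. *For each level $\rho$, the probability that a drawn point has $\|b\|\in[\rho,2\rho)$ and is not clean is at most $1/(8m\rho^2)$.*
2. *On likely events, every clean point raises an alarm at its level, and every alarm $(X,\rho)$ has $\|b\|\ge\rho/3$.*
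3. *On likely events, a search started from an alarm returns $\Delta\in\mathcal D_k$, for some $k$, with $\langle b,\Delta\rangle\ge\frac38\|b\|\sqrt{k/\ell}$.*

*Proof.* The function $\varphi(s)=\mathbb EP(Ru+d+s\xi/\tau)$ is $C\sqrt\ell$-Lipschitz. Averaging over both $\xi$ and $\zeta$,
$$\mathbb E\delta=\frac2h\Big(\varphi\big(\sqrt{\sigma^2+h^2}\big)-\varphi(\sigma)\Big)\le\frac{C\sqrt\ell\,h}\sigma .$$
By Markov's inequality, the probability in part 1 is at most
$$JA\,\mathbb E\delta/\rho\le C\ell^{13/2}\eta/\rho^2\le1/(8m\rho^2).$$

In each test, it is likely that the root mean square of the numbers $\langle b,\zeta\rangle$ lies in $[0.9\|b\|,1.1\|b\|]$. For a clean point, (6) and (9) give $\hat\delta\le5\rho/A$ and $|\hat D-\langle b,\zeta\rangle|\le3\rho/A$, so there is an alarm. Conversely, an alarm implies $\delta\le9\rho/A$ and $|\hat D-\langle b,\zeta\rangle|\le11\rho/A$ for all tested directions. This forces $\|b\|\ge\rho/3$ and proves part 2.

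If $\Pr_\zeta(\delta>9\rho/A)>1/A$ at a given point and level, an alarm has probability at most $(1-1/A)^J\le e^{-\ell}$. We may therefore assume that $\Pr_\zeta(\delta>9\rho/A)\le1/A$ at every alarm.

In the search, the signs of $\hat D(\zeta)$ and $\langle b,\zeta\rangle$ agree outside the event
$$E=\{\delta(\zeta)>9\rho/A\}\cup\{|\langle b,\zeta\rangle|\le11\rho/A\},$$
and $\Pr(E)\le28/A$. Fix $\Delta\in\mathcal D_k$. The number $\langle\hat b_k,\Delta\rangle$ differs from the empirical mean of $\operatorname{sign}(\langle b,\zeta\rangle)\langle\zeta,\Delta\rangle$ by at most the empirical mean of $2\cdot\mathbf 1_E|\langle\zeta,\Delta\rangle|$.

The first of these variables has expectation $\sqrt{2/\pi}\,\langle b,\Delta\rangle/\|b\|$. The second has expectation at most $2\sqrt{28k/A}\le\frac1{24}\sqrt{k/\ell}$. Both have subgaussian norm at most $C\sqrt k$. With $Ck\ell^2$ samples, each empirical mean is within $\frac1{24}\sqrt{k/\ell}$ of its expectation, except with probability $e^{-3k\ell}$. Since $|\mathcal D_k|\le(2m)^k\le e^{k\ell}$, it is likely that
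$$\Big|\langle\hat b_k,\Delta\rangle-\sqrt{2/\pi}\,\frac{\langle b,\Delta\rangle}{\|b\|}\Big|\le\frac18\sqrt{k/\ell}\qquad\text{for all }k\text{ and all }\Delta\in\mathcal D_k. \tag{10}$$

For some $k$, the $k$ largest entries of $|b|$ sum to at least $\|b\|\sqrt{k/\ell}$. Otherwise the $k$th largest entry would be less than $\|b\|/\sqrt{k\ell}$ for every $k$, which would give $\|b\|^2<\|b\|^2(1+\log m)/\ell\le\|b\|^2$. By (10), the search therefore stops, and its output has the stated property. ∎

The next lemma is the key step. A direction found at a single sample point improves the whole sampling distribution, because it has a short description. Let $M$ denote the smallest median of $P(X(\xi))$ in the current state.

**Lemma 9.** *On likely events, a move based on a point with scaled gradient $b$ and a vector $\Delta\in\mathcal D_k$ increases $M$ by at least $\frac14\|b\|\sqrt{k/\ell}$. Moreover, $\|b\|\ge1/(3\sqrt m)$, and $\|b\|\ge\|b'\|/6$ for the scaled gradient $b'$ of every clean point in that round.*

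*Proof.* The last two claims follow from Lemma 8, part 2, and the choice of the largest level.

Choose $\bar\rho$ with $\Pr(\|b(\xi)\|\le\bar\rho)\ge3/4$ and $\Pr(\|b(\xi)\|\ge\bar\rho)\ge1/4$. The probabilities in Lemma 8, part 1, sum to at most $1/6$. So, if $\bar\rho\ge m^{-1/2}$, each drawn point is clean with $\|b'\|\ge\bar\rho$ with probability at least $1/12$. It is likely that one of the $C\ell$ points has this property. Whether or not $\bar\rho\ge m^{-1/2}$, we conclude that
$$\|b\|\ge\bar\rho/6. \tag{11}$$

For each possible $\Delta$, let $X_\Delta(\cdot)$ and $M_\Delta$ be the sample map and the median that would result from moving by $\Delta$. Define
$$E_0=\{\xi:P(X(\xi))\ge M,\ \|b(\xi)\|\le\bar\rho\},\qquad E_\Delta=\{\xi:P(X_\Delta(\xi))\le M_\Delta\}.$$
These sets are determined before the points of the round are drawn, and each has Gaussian measure at least $1/4$. Apply (G2) and take a union bound over $k$ and $\mathcal D_k$. It is likely that every drawn $\xi$ is within $5\sqrt\ell$ of a point of $E_0$, and within $5\sqrt{k\ell}$ of a point of $E_\Delta$ for every $\Delta\in\mathcal D_k$ and every $k$. It is also likely that $\|\xi\|_\infty\le C\sqrt\ell$.

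Consider the chosen $\xi$ and $\Delta$, and let $\xi_0\in E_0$ and $\xi_1\in E_\Delta$ be such nearby points. Convexity at $X(\xi_0)$ gives
$$P(X(\xi))\ge M-5\sigma\sqrt\ell\,\bar\rho .$$
Let $\tau'=\tau+|\Delta|$. Then
$$\tau\circ\big(X_\Delta(\xi_1)-X(\xi)\big)=\Delta+\sigma\Big[\frac\tau{\tau'}\circ(\xi_1-\xi)+\Big(\frac\tau{\tau'}-1\Big)\circ\xi\Big].$$
The last term in brackets has at most $k$ nonzero entries, so the bracket has norm at most $C\sqrt{k\ell}$. Convexity at $X(\xi)$ now gives
$$M_\Delta\ge P(X_\Delta(\xi_1))\ge M+\langle b,\Delta\rangle-C\sigma\sqrt{k\ell}\,(\|b\|+\bar\rho).$$
Apply Lemma 8, part 3, and (11), and take the constant in $\sigma=c/\ell$ small. ∎

#### 2.4.4 Proof of Theorem 7

We work on the likely events above.

*Cost and part 2.* By (7) and (8), $|M-RP(u)|\le C\ell$ in every state that survives the restart check. Sum Lemma 9 over the moves of one pass, omitting a final move that causes a restart. This gives $\sum\|b\|\sqrt k\le C\ell^{3/2}$. Since $\|b\|\ge1/(3\sqrt m)$ and $k\ge1$,
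$$\sum\sqrt k\le C\sqrt m\,\ell^{3/2},\qquad \sum k\le Cm\ell^3,\qquad \sum\|b\|^2\le C\ell^3. \tag{12}$$
As $\|\tau\|\le\sqrt m+\sum\sqrt k$, part 2 follows, with a constant independent of $\kappa$.

The searches of a pass, including a possible final one, cost $O(m\ell^5)$ calls. Each round costs $O(\ell^4)$ further calls. There are $O(\ell)$ passes, so the total is $O(T\ell^5)=O_\kappa(m\ell^{11})$.

*Part 1.* In the completed pass, let $g_t=\mathbb E\nabla P(X(\xi))$ for the state at the start of round $t$. Set $g=T^{-1}\sum_tg_t\in\partial P(0)$. By convexity,
$$R\langle\nabla P(X),u\rangle\ge P(X)-P(X-Ru)\ge RP(u)-2N(X-Ru).$$
Take expectations and use (7) and (8). If the constant in $R$ is large, then $\langle g_t,u\rangle\ge1/4$ for every $t$.

*The total variance.* The martingale estimates below are applied to each pass, stopped if it restarts. Let $\mathbb E_t$ denote expectation given the history before round $t$, and put $v_t=\mathbb E_t\|b(\xi)\|^2$. Let $Y_t$ equal $\|b\|^2$ at the first point of step (b) if that point is clean, and $0$ otherwise. Summing Lemma 8, part 1, over the levels gives
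$$v_t\le\mathbb E_tY_t+C\ell/m .$$
In a completed pass, Lemma 9 and (12) give $\sum Y_t\le C\ell^3$.

By (7), $0\le Y_t\le y_*:=C\ell$. Hence $\mathbb E_te^{-Y_t/y_*}\le e^{-\mathbb E_tY_t/(2y_*)}$. Markov's inequality for the resulting supermartingale shows that $\sum\mathbb E_tY_t\le2\sum Y_t+2y_*\ell$ is likely. Therefore
$$\sum_tv_t\le C\ell\,T/m. \tag{13}$$

*Part 3.* Fix $y\ne0$ in $\mathcal Y\cup\{\Pi u\}$. This vector is determined when the pass begins. Let $\tau_t$ be the value of $\tau$ at the start of round $t$. For the vectors drawn in step (a), put
$$a_t=\|\tau_t\circ y\|,\qquad V_t=\frac{P(X(\xi))-P(X(\xi'))}\sigma,\qquad W_t=\frac{\langle\xi,\tau_t\circ y\rangle}{a_t}.$$
Gaussian integration by parts and (G1) give
$$\mathbb E_tV_tW_t=\langle g_t,y\rangle/a_t,\qquad \mathbb E_tV_t^2\le2v_t .$$

The variable $W_t$ is standard Gaussian, and $V_t$ has subgaussian norm at most $C\sqrt\ell$. Thus $|V_t|\le C\ell$ and $|W_t|\le C\sqrt\ell$, except with probability $e^{-2\ell}$. Truncating $V_tW_t$ to this event changes its conditional mean by at most $C\sqrt\ell\,e^{-\ell}\le1/T$. The truncated product is bounded by $C\ell^{3/2}$ and has conditional second moment at most $C\ell v_t$. By (F) and (13), it is likely that
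$$\max_{s\le T}\Big|\sum_{t\le s}\Big(V_tW_t-\frac{\langle g_t,y\rangle}{a_t}\Big)\Big|\le C\ell^{3/2}\sqrt{T/m}.$$

The weights $a_t$ are nondecreasing and at most $\|\tau\circ y\|$. By summation by parts, inserting them multiplies this bound by at most $2\|\tau\circ y\|$. Oracle errors change each $V_t$ by at most $2\vartheta/\sigma$. Altogether,
$$|\langle\hat g-g,y\rangle|\le C\Big(\frac{\ell^{3/2}}{\sqrt{mT}}+\eta\,\ell^{5/2}\Big)\|\tau\circ y\|\le\frac{\kappa\,\|\tau\circ y\|}{m\ell^{3/2}},$$
by the choices of $T$ and $\eta$. We have used at most $(m\ell)^C$ likely events, which completes the proof. ∎

### 2.5 Run-and-Inspect Method and complexity analysis

By John's theorem, after an affine change of variables $K$ contains the centered unit ball and lies in the centered ball of radius $n$. Let $\kappa$ be a small absolute constant, and take $\eta$ from Theorem 7.

> **Algorithm 2 (Run-and-Inspect with inexact cuts).** Set $\mathcal X=K$ and repeat the following steps $\lceil Cn\Lambda\rceil$ times.
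>
> 1. **Run.** Compute the center $z$ and the design $\nu$ of $\mathcal X$, and evaluate $F(z)$. For the rest of this iteration, use affine coordinates in which $z=0$ and $\nu$ has identity covariance.
> 2. Choose $x_1,\dots,x_m$ and $S$ as in Lemma 6, which applies by Lemma 3. Define linear maps
> $$Uw=\frac1m\sum_iw_ix_i,\qquad y(x)=\big(\langle mS^{-1}x_i,x\rangle\big)_{i=1}^m .$$
> 3. **Inspect.** Apply Algorithm 1 to $P(w)=p(Uw)$, where $p$ is the $\varepsilon$-directional derivative at $z$. Evaluate it by Lemma 5.
> 4. **Cut.** Keep the points $x\in\mathcal X$ that satisfy
> $$\langle\hat g,y(x)\rangle\le s(x):=\frac{\kappa Z\,\|\tau\circ y(x)\|}{m\ell^{3/2}} .$$
>
> Stop early if Algorithm 1 aborts or $\mathcal X$ is no longer full. Return the center with the smallest value of $F$.

*Proof of Theorem 2.* We prove the error bound $3\varepsilon$. Replacing $\varepsilon$ by $\varepsilon/3$ changes only the constants.

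*Cost.* Since $m=O(n\log n)$, the hypothesis on $\beta$ implies $\beta\le\eta\varepsilon/40$. So Lemma 5 supplies the oracle required by Theorem 7, at a cost of $O(\Lambda)$ evaluations per call. The total number of evaluations is
$$O(n\Lambda\cdot m\ell^{11}\cdot\Lambda)=O(n^2\Lambda^2\ell^{12}).$$

*Good points.* Let $f^*=\inf_Kf$. Choose $x'\in K$ with $f(x')\le f^*+\varepsilon/2$, and put $\theta=\varepsilon/(2B)$. In the John coordinates, consider the $2n$ points $(1-\theta)x'\pm\theta e_j$. They lie in $K$ and satisfy $f\le f^*+\varepsilon$. Call them *good*.

In each iteration, apply Theorem 7 with $\mathcal Y=\{y(x):x\text{ good}\}$ and $\Pi w=y(Uw)$. For large $C_0$, its conclusions hold in all iterations with probability at least $1-\gamma$. Assume that they do. Suppose, for a contradiction, that every center has $f(z)>f^*+2\varepsilon$.

*Good points survive.* By construction, $Uy(x)=x$. For a good point $x$, inequality (4) gives
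$$\langle g,y(x)\rangle\le P(y(x))=p(x)\le0 .$$
Part 3 of Theorem 7 then gives $\langle\hat g,y(x)\rangle\le s(x)$. Thus no good point is removed, and $\mathcal X$ remains full.

*Every cut makes progress.* By (5), $\|mS^{-1}x_i\|\le2\sqrt{2n}$, so $\mathbb E_\nu y_i(x)^2\le8n$. Part 2 of Theorem 7 and $n\le m$ give
$$\big(\mathbb E_\nu s^2\big)^{1/2}\le C\kappa Z. \tag{14}$$

Put $w_0=Uu$. Since $\|u\|_\infty=1$, (5) implies
$$\langle a,w_0\rangle\le30\,\mathbb E_\nu|\langle a,x\rangle|\le30\|a\|\qquad\text{for all }a. \tag{15}$$
Hence $\|w_0\|\le30$ and $\|y(w_0)\|_\infty\le C\sqrt n$, so $s(w_0)\le C\kappa Z$.

Every element of $\partial P(0)$ vanishes on $\ker U$, and $y(w_0)-u\in\ker U$. Parts 1 and 3 of Theorem 7 therefore give, for small $\kappa$,
$$\langle\hat g,y(w_0)\rangle\ge\langle g,u\rangle-s(w_0)\ge Z/8 .$$
Applying (15) to the linear functional $x\mapsto\langle\hat g,y(x)\rangle$, we obtain
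$$\mathbb E_\nu|\langle\hat g,y(x)\rangle|\ge Z/240. \tag{16}$$

For small $\kappa$, (14) and (16) verify the hypothesis of Theorem 4. That hypothesis does not depend on the choice of affine coordinates. So $\Psi(\mathcal X)$, computed in the fixed John coordinates, increases by at least $c_0$ in each iteration.

*Conclusion.* By Lemma 3, the potential starts at no less than $-Cn\log n$. It stays below $Cn\log(n/\theta)$ as long as the good points survive. For a sufficiently large constant in the iteration count, this is a contradiction. Hence some center has $f(z)\le f^*+2\varepsilon$, and the output satisfies
$$F(\bar x)\le f^*+2\varepsilon+\beta\le\inf_KF+2\varepsilon+2\beta\le\inf_KF+3\varepsilon .\qquad∎$$

**Remark 2.** The proof uses only the bound on the size of each evaluation error. Theorem 2 therefore also holds when an adversary chooses each error in $[-\beta,\beta]$ after seeing the preceding computation. In that model, the guarantee is $f(\bar x)-\inf_Kf\le\varepsilon$.

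## 3 Conclusions

We have shown that a function within $\beta$ of a convex function can be globally minimized to error $\tilde O(n\beta)$ with $\tilde O(n^2)$ evaluations. Neither dependence on $n$ can be improved by more than polylogarithmic factors.

Two questions remain. First, computing the center in Algorithm 2 involves maximizing convex quadratics over the candidate set, and we do not know whether the same query bound is achievable in polynomial time. Second, our noise tolerance is smaller than the $\varepsilon/n$ of [2] by a polylogarithmic factor, and the optimal logarithmic factors are unknown.
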